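# The sharp constant in Morrey's inequality: the exact solution in the plane, and asymptotically exact bounds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp constant and all extremal functions of Morrey's inequality on $\mathbb R^2$, for every $p>2$. The constant is an explicit infinite product, and the extremal is the Legendre transform of an explicit series. For all $p>n\ge2$ we show that the $p$-th power of the sharp constant $C_{n,p}$ lies between an explicit Gamma-function expression and $\gamma_n$ times that expression, where $\gamma_n\le\sqrt{2\pi/e}$. The lower bound becomes exact as $p\downarrow n$ and the upper bound as $p\to\infty$. In particular, $C_{n,p}^p\sim(ep)^{(n-1)/2}$ as $p\to\infty$.

## 1. Introduction

Let $n<p<\infty$, and let $\mathcal D^{1,p}(\mathbb R^n)$ be the space of continuous functions with weak gradient in $L^p$. We write $C_{n,p}$ for the smallest constant in Morrey's inequality
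$$
\sup_{x\ne y}\frac{|v(x)-v(y)|}{|x-y|^{1-n/p}}\le C_{n,p}\,\|\nabla v\|_{L^p(\mathbb R^n)},\qquad v\in\mathcal D^{1,p}(\mathbb R^n).
$$
For $p<n$, the corresponding sharp Sobolev inequality was found by Aubin [3] and Talenti [12]. For $p>n$ it is elementary that $C_{1,p}=1$. Hynd and Seuffert [8] pose the problem of finding $C_{n,p}$ and the extremal functions for $n\ge2$. It is also recorded as open in [4, 5]. To my knowledge, $C_{n,p}$ was not known for any pair with $2\le n<p<\infty$.

### Previous results

Hynd and Seuffert [8] proved that nonconstant extremals exist and are unique up to the symmetries of the inequality. They showed that extremals solve $-\Delta_pu=c(\delta_{x_0}-\delta_{y_0})$, and described their symmetry, regularity and behaviour at infinity [8, 9]. Hynd, Larson and Lindgren [6] proved that normalized extremals are $O(|x|^{-\beta})$ for every $\beta<\beta_p$, where
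$$
\beta_p=-\frac13+\frac2{3(p-1)}+\sqrt{\Big(-\frac13+\frac2{3(p-1)}\Big)^2+\frac13}.
$$
The standard proofs of the inequality and radial test functions determine $C_{n,p}$ up to a factor depending on $n$; see [5]. Brasco, Prinari and Zagati [4] proved that $C_{n,p}\to1$ as $p\to\infty$.

### The plane

Throughout the paper,
$$
m=p-1,\qquad b=p-2,\qquad \lambda_j=\tfrac12\Big(\sqrt{b^2+mj^2}-b\Big)\quad(j\ge0).
$$
Thus $\lambda_j(\lambda_j+b)=mj^2/4$ and $0=\lambda_0<\lambda_1<\lambda_2=1<\lambda_3<\cdots$.

**Theorem 1.** *For $2<p<\infty$,*
$$
C_{2,p}^{\,p}=\frac1\pi\Big(\frac{p-1}{p-2}\Big)^{p-1}\prod_{k=1}^\infty\frac{T(\lambda_{2k-1})}{T(\lambda_{2k})},
\qquad T(\lambda)=\frac{(\lambda+p-2)^{p-1}}{\lambda\,(\lambda+p-1)^{p-2}}. \tag{1.1}
$$
*Equivalently,*
$$
C_{2,p}^{\,p}=\sqrt{\frac{m^m}{b^b}}\;\exp\Bigg\{\frac{pb}{\pi}\int_0^\infty\Big(\frac1{b^2+t^2}-\frac1{p^2+t^2}\Big)\log\coth\Bigg(\frac\pi2\sqrt{\frac{b^2+t^2}{m}}\Bigg)dt\Bigg\}. \tag{1.2}
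$$

For example, $C_{2,4}\approx1.278$.

To describe the extremals, put
$$
G(s)=\prod_{k=1}^\infty\frac{2k}{2k-1}\cdot\frac{s+b+\lambda_{2k-1}}{s+b+\lambda_{2k}},\qquad L=\frac{G(1)}m,\qquad M=\frac{G(0)}b, \tag{1.3}
$$
and, for odd and even $j\ge1$ respectively,
$$
a_j=\frac{4\,G(\lambda_j)}{\pi j\,(2\lambda_j+b)(\lambda_j-1)},\qquad
c_j=\frac{2}{(\lambda_j+m)(2\lambda_j+b)\,G(\lambda_j)}.
$$
Let $D=\mathbb R^2\setminus([0,1]\times\{0\})$. For $\xi=q(\cos\theta,\sin\theta)\in D$ with $0\le\theta\le2\pi$, set
$$
\Phi=\sum_{j=1,3,5,\dots}a_j\,q^{\lambda_j}\sin\frac{j\theta}2\qquad(q\le1), \tag{1.4}
$$
$$
\Phi=Lq\cos\theta-M+\frac{q^{-b}}{bm\,G(0)}+\sum_{j=2,4,6,\dots}c_j\,q^{-b-\lambda_j}\cos\frac{j\theta}2\qquad(q\ge1). \tag{1.5}
$$

**Theorem 2.** *Formulas (1.4) and (1.5) define one smooth function on $D$, and $\nabla\Phi$ is a diffeomorphism of $D$ onto $\{x_1>0\}\setminus\{Le_1\}$. The function $u$ defined by*
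$$
u(\nabla\Phi(\xi))=\xi\cdot\nabla\Phi(\xi)-\Phi(\xi)
$$
*extends to an element of $\mathcal D^{1,p}(\mathbb R^2)$ that is odd in $x_1$. The extremals of Morrey's inequality on $\mathbb R^2$ are exactly the functions $\alpha\,(u\circ S)+\alpha'$, where $\alpha,\alpha'\in\mathbb R$ and $S$ is a similarity. For $x_1>0$ and large $|x|$,*
$$
u(x)\asymp x_1\,|x|^{-1-\beta_p}. \tag{1.6}
$$

So in the plane the endpoint exponent of [6] is attained and cannot be improved.

Theorem 1 also evaluates the best constant $\Lambda$ in the Hardy–Morrey inequality
$$
\Lambda\,\big\|v/\operatorname{dist}(\cdot,\partial\Omega)^{1-2/p}\big\|_\infty^p\le\|\nabla v\|_p^p,\qquad v\in C_c^\infty(\Omega),
$$
for every convex open set $\Omega\subsetneq\mathbb R^2$. By [7, Theorems A and B], this constant is $2C_{2,p}^{-p}$.

### All dimensions

For $p>n\ge2$ let $\kappa=\frac{p-1}{n-1}$ and
$$
A_{n,p}=\frac1{|S^{n-1}|}\Big(\frac{p-1}{p-n}\Big)^{p-1}\Bigg(\frac{2\sqrt\pi\;\Gamma(\frac{\kappa+1}2)}{\Gamma(\frac\kappa2)}\Bigg)^{n-1},
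\qquad
\gamma_n=|S^{n-1}|\Big(\frac{n-1}{2\pi e}\Big)^{\frac{n-1}2}.
$$

**Theorem 3.** *For all $p>n\ge2$,*
$$
A_{n,p}<C_{n,p}^{\,p}<\gamma_n\,A_{n,p}. \tag{1.7}
$$
*The sequence $\gamma_n$ decreases from $\gamma_2=\sqrt{2\pi/e}\approx1.52$ to $\sqrt2$. Moreover:*

1. *In each dimension both constants in (1.7) are optimal. We have $C_{n,p}^p/A_{n,p}=1+O((p-n)^2)$ as $p\downarrow n$, and $C_{n,p}^p/A_{n,p}\to\gamma_n$ as $p\to\infty$. In particular,*
$$
C_{n,p}^{\,p}\sim\frac{2^{n-1}}{|S^{n-1}|}\Big(\frac{n-1}{p-n}\Big)^{n-1}\quad(p\downarrow n),\qquad
C_{n,p}^{\,p}\sim(ep)^{\frac{n-1}2}\quad(p\to\infty).
$$
2. *For all $p>n\ge3$ we have $A_{n,p}^{1/p}<C_{n,p}<1.07\,A_{n,p}^{1/p}$.*

Thus $A_{n,p}^{1/p}$ gives $C_{n,p}$ with relative error $O(1/p)$, uniformly in $n$. I do not obtain the exact value of $C_{n,p}$ for $n\ge3$.

### Methods

The linearization of the planar $p$-Laplace equation by the hodograph transform is classical; see Aronsson [2] and Iwaniec–Manfredi [10]. It was combined with Wiener–Hopf factorization for crack problems in power-law materials by Amazigo [1]. We use this combination to write down $\Phi$. We then prove that $\Phi$ is strictly convex along rays, which allows the transform to be inverted globally.

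Theorem 3 uses the classical method of prescribed level surfaces and flow lines [11]. The new ingredient is a foliation of the half-space by spheres, depending on $\kappa$, for which the two resulting bounds nearly coincide.

Besides textbook facts, the proofs use one result from the literature, and only to classify the extremals: *the Hölder quotient of a nonconstant $v\in\mathcal D^{1,p}(\mathbb R^n)$ attains its supremum at a pair of distinct points* [8, Theorem 6.1].

We write $H=\{x_1>0\}$. In Sections 2–4, $n=2$.

## 2. The function $G$

For $s\in\mathbb C$ define $\mu$, up to sign, by
$$
\mu^2=s(s+b)/m .
$$
Even meromorphic functions of $\mu$ are meromorphic functions of $s$. We have $\mu=\pm j/2$ exactly when $s=\lambda_j$ or $s=-b-\lambda_j$.

**Lemma 4.** *The product (1.3) defines a meromorphic function. It has no zeros or poles in $\operatorname{Re}s\ge-b$ and is positive on $[-b,\infty)$. Moreover,*
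$$
G(s)\,G(-b-s)=\pi\mu\cot\pi\mu, \tag{2.1}
$$
$$
|G(s)|^2\sim\pi|s|/\sqrt m\quad\text{uniformly as }s\to\infty\text{ in }\operatorname{Re}s\ge-b/2. \tag{2.2}
$$
*For real $s>-b/2$, with $\nu(t)=\frac12\sqrt{(b^2+t^2)/m}$,*
$$
G(s)^2=\frac{\pi(s+b)}{\sqrt m}\exp\Big\{\frac2\pi\int_0^\infty\frac{2s+b}{(2s+b)^2+t^2}\,\log\coth\pi\nu(t)\,dt\Big\}. \tag{2.3}
$$

*Proof.* Put $z=s+b/2$ and $v_j=j\sqrt m/2$. Then $s+b+\lambda_j=z+v_j+\delta_j$, where $0<\delta_j=O(1/j)$. Hence the $k$-th factor of (1.3) is $1+O(k^{-2})$, locally uniformly in $s$. This gives the first assertions.

Since $(s+b+\lambda_j)(\lambda_j-s)=m(j^2/4-\mu^2)$,
$$
G(s)G(-b-s)=\prod_{k\ge1}\frac{1-\mu^2/(k-\frac12)^2}{1-\mu^2/k^2}=\pi\mu\cot\pi\mu .
$$

With $E_j=1+\delta_j/(z+v_j)$, Euler's product for $\Gamma$ gives
$$
G(s)=\sqrt\pi\,\frac{\Gamma(1+z/\sqrt m)}{\Gamma(\frac12+z/\sqrt m)}\prod_{k\ge1}\frac{E_{2k-1}}{E_{2k}}.
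$$
In $\operatorname{Re}z\ge0$ we have $|E_j-1|\le\delta_j/v_j=O(j^{-2})$, and $E_j\to1$ as $z\to\infty$. So the last product tends to $1$, and Stirling's formula gives (2.2).

The function $\log\big(\sqrt m\,|G(s)|^2/(\pi|s+b|)\big)$ is harmonic on $\operatorname{Re}s\ge-b/2$ and tends to $0$ at infinity. At $s=(-b+it)/2$ we have
$$
-b-s=\bar s,\qquad \mu=i\nu(t),\qquad |s+b|=\sqrt m\,\nu(t).
$$
By (2.1), the boundary values of this function are $\log\coth\pi\nu(t)$. The Poisson formula gives (2.3). ∎

## 3. The hodograph potential

We work with the linear equation
$$
\Phi_{qq}+m\Big(\frac{\Phi_q}q+\frac{\Phi_{\theta\theta}}{q^2}\Big)=0. \tag{3.1}
$$
With $\tau=\log q$ it reads $\Phi_{\tau\tau}+b\Phi_\tau+m\Phi_{\theta\theta}=0$. So it is invariant under dilations of $q$ and obeys the strong maximum principle. The functions $q^s\cos\mu(\pi-\theta)$ are solutions.

For $q>0$ and $0\le\theta\le2\pi$, define
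$$
\Phi(q,\theta)=Lq\cos\theta-M+\frac1{2\pi i}\int_{-b/2-i\infty}^{-b/2+i\infty}\frac{G(s)}{s(s-1)(s+b)}\,\frac{\cos\mu(\pi-\theta)}{\cos\pi\mu}\,q^s\,ds. \tag{3.2}
$$

**Lemma 5.** *The function (3.2) is $C^1$ on $(0,\infty)\times[0,2\pi]$ and has the expansions (1.4) and (1.5). It defines a smooth real solution of (3.1) on $D$.*

*Proof.* On the line of integration $\mu=i\nu$ with $\nu=|s|/\sqrt m$. The quotient of cosines is $P=\cosh\nu(\pi-\theta)/\cosh\pi\nu$, so $|P|\le1$ and $|P_\theta|\le\nu$. By (2.2), the integrand is $O(|s|^{-5/2})$ and its first derivatives in $(q,\theta)$ are $O(|s|^{-3/2})$, locally uniformly on $(0,\infty)\times[0,2\pi]$. This proves the $C^1$ assertion. For $0<\theta<2\pi$, $P$ and its derivatives decay exponentially in $|s|$. So $\Phi$ is smooth there and solves (3.1).

Next we close the contour. On the circle $|s+b/2|=\sqrt m\,(k+\frac14)$, with $k$ a large integer, we have $|\mu|=k+\frac14+O(1/k)$. Hence $\mu$ is at distance at least $\frac18$ from $\frac12\mathbb Z$, and
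$$
|\cos\pi\mu|\asymp|\sin\pi\mu|\asymp e^{\pi|\operatorname{Im}\mu|}\ge|\cos\mu(\pi-\theta)|.
$$
By (2.1) and (2.2), $G(s)=O(k^{1/2})$ on the whole circle. So the integrand is $O(k^{-5/2}|q^s|)$ there. We may therefore close the contour to the right if $q\le1$, and to the left if $q\ge1$.

*The case $q\le1$.* The integral term in (3.2) is minus the sum of the residues at $0$, at $1$, and at $\lambda_j$ for odd $j$. The residues at $0$ and $1$ are $-M$ and $Lq\cos\theta$, so their contributions cancel the first two terms of (3.2). For the other poles, write
$$
\frac{\cos\mu(\pi-\theta)}{\cos\pi\mu}=\cos\mu\theta+\tan\pi\mu\,\sin\mu\theta .
$$
At $s=\lambda_j$, $\mu=j/2$, we have $s(s+b)=mj^2/4$ and $d\mu/ds=(2\lambda_j+b)/(mj)$. The residue is therefore $-a_jq^{\lambda_j}\sin(j\theta/2)$. This gives (1.4).

*The case $q\ge1$.* By (2.1),
$$
\frac{G(s)}{\cos\pi\mu}=\frac{\pi\mu}{G(-b-s)\sin\pi\mu}.
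$$
So the poles to the left of the line are $-b$ and $-b-\lambda_j$ for even $j\ge2$. The residue at $-b$ is $q^{-b}/(bmG(0))$. At $s=-b-\lambda_j$, $\mu=j/2$, we have $d\mu/ds=-(2\lambda_j+b)/(mj)$, and the residue is
$$
\frac{q^{-b-\lambda_j}}{\frac{mj^2}4(-m-\lambda_j)\,G(\lambda_j)}\cdot\frac j2\cos\frac{j\theta}2\cdot\frac{-mj}{2\lambda_j+b}=c_j\,q^{-b-\lambda_j}\cos\frac{j\theta}2 .
$$
This gives (1.5).

The coefficients $a_j$ and $c_j$ are real and $O(j^{-5/2})$. The series (1.5) is smooth and $2\pi$-periodic in $\theta$ for $q>1$. Hence $\Phi$ is also a smooth solution across the ray $\{\theta=0,\ q>1\}$. ∎

**Lemma 6.** *We have $\Phi_{qq}>0$ and $\det\nabla^2\Phi<0$ everywhere in $D$.*

*Proof.* Let $\theta=0$ or $\theta=2\pi$. By (1.4), $\Phi=0$ for $q\le1$. By (1.5) and $c_j>0$, we have $\Phi_{qq}>0$ for $q>1$. Since $\Phi$ is $C^1$, the functions $\Phi(\cdot,0)$ and $\Phi(\cdot,2\pi)$ are convex on $(0,\infty)$.

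For $0<h<1$ let
$$
W_h(q,\theta)=\Phi((1+h)q,\theta)+\Phi((1-h)q,\theta)-2\Phi(q,\theta).
$$
This function is continuous on $(0,\infty)\times[0,2\pi]$, solves (3.1) inside, and is nonnegative for $\theta\in\{0,2\pi\}$. By (1.4) and (1.5), it tends to $0$ uniformly in $\theta$ as $q\to0$ and as $q\to\infty$. The maximum principle gives $W_h\ge0$.

Dividing by $h^2$ and letting $h\to0$, we get $q^2\Phi_{qq}\ge0$ for $0<\theta<2\pi$. The function $q^2\Phi_{qq}=\Phi_{\tau\tau}-\Phi_\tau$ solves (3.1) and is not identically zero. By the strong maximum principle it is positive. The ray $\{\theta=0,\ q>1\}$ was treated above.

Let $(h_{ij})$ be the Hessian of $\Phi$ in the orthonormal polar frame. Then $h_{11}=\Phi_{qq}$, and (3.1) says that
$$
h_{11}+m\,h_{22}=0. \tag{3.3}
$$
Hence $\det\nabla^2\Phi=-h_{11}^2/m-h_{12}^2<0$. ∎

## 4. Proofs of Theorems 1 and 2

Put $X=\nabla\Phi$ and $U=\xi\cdot\nabla\Phi-\Phi=q\Phi_q-\Phi$ on $D$. By Lemma 6, $X$ is a local diffeomorphism.

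### Step 1. Boundary behaviour

Any sequence that leaves all compact subsets of $D$ has a subsequence of one of the following three types.

**(a)** $q\to\infty$. By (1.5), uniformly in $\theta$,
$$
X=Le_1-\frac{q^{-m}}{mG(0)}(\cos\theta,\sin\theta)+O(q^{-m-1}),\qquad U\to M. \tag{4.1}
$$

**(b)** $q\to0$. Write $\lambda=\lambda_1\in(0,1)$ and note that $a_1<0$. Since $\partial_{\xi_1}=\cos\theta\,\partial_q-q^{-1}\sin\theta\,\partial_\theta$,
$$
\partial_{\xi_1}\Big(q^\lambda\sin\frac\theta2\Big)=-q^{\lambda-1}\sin\frac\theta2\,\Big[(1-\lambda)\cos^2\frac\theta2+\lambda\sin^2\frac\theta2\Big].
$$
The inequality $|\sin(j\theta/2)|\le j\sin(\theta/2)$ holds on $[0,2\pi]$ for all integers $j\ge1$. It gives
$$
\partial_{\xi_1}\Big(q^{\lambda_j}\sin\frac{j\theta}2\Big)=O\Big(j^2q^{\lambda_j-1}\sin\frac\theta2\Big).
$$
So the first term of (1.4) dominates. For small $q$, uniformly in $\theta$,
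$$
|X|\asymp q^{\lambda-1},\qquad X_1\asymp q^{\lambda-1}\sin\frac\theta2,\qquad U\asymp q^\lambda\sin\frac\theta2 . \tag{4.2}
$$
In particular $X_1>0$ and $|X|\to\infty$.

**(c)** $q\to q_0\in(0,1]$, and $\theta\to0$ or $\theta\to2\pi$. By Lemma 5, $X$ stays bounded. Both $\Phi$ and $\Phi_q$ vanish at the limit point, also when $q_0=1$. So $X_1\to0$ and $U\to0$.

### Step 2. $X$ is a diffeomorphism of $D$ onto $H\setminus\{Le_1\}$

By Step 1, $\liminf X_1\ge0$ along every sequence that leaves all compact subsets of $D$. If $X_1\le0$ somewhere, then $X_1$ attains its minimum in $D$. This is impossible because $X$ is an open map. Hence $X(D)\subset H$.

By Lemma 6 and (4.1), $\Phi_q=X\cdot(\cos\theta,\sin\theta)$ increases strictly to $L\cos\theta$ along each ray. So $X$ omits the value $Le_1$.

By Step 1, the map $X:D\to H\setminus\{Le_1\}$ is proper. A proper local diffeomorphism between connected manifolds is a covering map. By (4.1), the image of a large circle $|\xi|=R$ winds once around $Le_1$, so it generates the fundamental group of $H\setminus\{Le_1\}$. Hence the covering has one sheet.

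### Step 3. The function $u$

Define $u=U\circ X^{-1}$. Since $dU=\xi\cdot dX$, at the point $x=X(\xi)$ we have
$$
\nabla u=\xi,\qquad \nabla^2u=(\nabla^2\Phi)^{-1}.
$$
In the polar frame at $\xi$, whose first vector is parallel to $\nabla u$, (3.3) gives
$$
\Delta_pu=q^{p-2}(m\,u_{11}+u_{22})=q^{p-2}\,\frac{m\,h_{22}+h_{11}}{\det\nabla^2\Phi}=0 .
$$

By Steps 1 and 2, the limits $x\to Le_1$, $|x|\to\infty$ and $x\to x_0\in\partial H$ correspond to (a), (b) and (c) respectively. So $u$ extends continuously to $\overline H$, with $u(Le_1)=M$ and $u=0$ on $\partial H$. Its gradient is bounded outside any neighbourhood of $Le_1$.

By (4.1), with $r=|x-Le_1|\to0$,
$$
|\nabla u|^{p-2}\nabla u=-\frac1{mG(0)}\,\frac{x-Le_1}{r^2}+o(1/r). \tag{4.3}
$$
Thus $|\nabla u|^p=O(r^{-p/m})$ near $Le_1$, which is integrable because $p/m<2$. By (4.2), $|\nabla u|\asymp|x|^{-1/(1-\lambda)}$ at infinity. Hence $\nabla u\in L^p(H)$.

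Extend $u$ to be odd in $x_1$. The extension is continuous, and smooth off a line and two points, with gradient in $L^p$. So $u\in\mathcal D^{1,p}(\mathbb R^2)$.

Also by (4.2), $u/x_1\asymp q\asymp|x|^{-1-\beta}$ for large $|x|$, where $\beta=\lambda/(1-\lambda)$. The relation $\lambda(\lambda+b)=m/4$ becomes $3m\beta^2+(2m-4)\beta-m=0$, whose positive root is $\beta_p$. This proves (1.6).

### Step 4. Extremality

Let $\sigma=2\pi/(mG(0))$. Integrating by parts outside a small disc about $Le_1$ and using (4.3), we obtain
$$
\int_H|\nabla u|^{p-2}\nabla u\cdot\nabla w=\sigma\,w(Le_1)
$$
for $w\in C_c^\infty(H)$, and hence for $w\in W_0^{1,p}(H)$. For $v\in C_c^\infty(\mathbb R^2)$, the choice $w(x)=v(x)-v(-x_1,x_2)$ gives
$$
\int_{\mathbb R^2}|\nabla u|^{p-2}\nabla u\cdot\nabla v=\sigma\,\big(v(Le_1)-v(-Le_1)\big). \tag{4.4}
$$
The gradient of any $v\in\mathcal D^{1,p}$ is an $L^p$ limit of gradients of test functions. By Morrey's inequality, (4.4) therefore holds for all $v\in\mathcal D^{1,p}$. Taking $v=u$ gives
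$$
\|\nabla u\|_p^p=2M\sigma=\frac{4\pi}{bm}.
$$
Hölder's inequality in (4.4) now yields
$$
|v(Le_1)-v(-Le_1)|\le\frac{2M}{\|\nabla u\|_p}\,\|\nabla v\|_p, \tag{4.5}
$$
with equality if and only if $\nabla v$ is a constant multiple of $\nabla u$.

Any two distinct points can be moved to $\pm Le_1$ by a similarity, and Morrey's inequality is invariant under similarities. Hence $u$ is an extremal and
$$
C_{2,p}^{\,p}=\frac{(2M)^p}{(2L)^{b}}\cdot\frac{bm}{4\pi}=\frac1\pi\Big(\frac mb\Big)^m\,\frac{G(0)^p}{G(1)^b}. \tag{4.6}
$$
If $v$ is any nonconstant extremal, its Hölder quotient attains its supremum by [8, Theorem 6.1]. After a similarity, equality holds in (4.5), so $v=\alpha u+\alpha'$. This proves Theorem 2.

By (2.1), $G(0)G(-b)=1$. Therefore
$$
\frac{G(0)^p}{G(1)^b}=\frac{G(0)^m}{G(-b)\,G(1)^b}=\prod_{k\ge1}\frac{T(\lambda_{2k-1})}{T(\lambda_{2k})},
$$
where the factors $2k/(2k-1)$ cancel because $m=1+b$. This gives (1.1). Inserting (2.3), with $s=0$ and $s=1$, into (4.6) gives (1.2). This proves Theorem 1. ∎

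## 5. Proof of Theorem 3

Now let $n\ge2$ be arbitrary. Put
$$
d=n-1,\qquad \kappa=\frac md>1,\qquad \varepsilon=1-\frac1\kappa=\frac{p-n}{p-1},
$$
$$
\ell=\kappa\int_0^{\pi/2}\cos^\kappa\phi\,d\phi=\frac{\sqrt\pi\,\Gamma(\frac{\kappa+1}2)}{\Gamma(\frac\kappa2)} .
$$
In this notation $A_{n,p}=(2\ell)^d\varepsilon^{-m}/|S^d|$.

Let $K$ be the infimum of $\int_H|\nabla w|^p$ over all $w\in\mathcal D^{1,p}(\mathbb R^n)$ that are odd in $x_1$ and satisfy $w(\ell e_1)=1$. By mollification, the infimum over smooth $w$ is the same. Replacing a function $v$ by its odd part preserves $v(\ell e_1)-v(-\ell e_1)$ and does not increase $\|\nabla v\|_p$. By similarity invariance,
$$
C_{n,p}^{\,p}=\frac{2^p}{(2\ell)^{p-n}\,2K}=\frac{2^d}{\ell^{\,m-d}K}. \tag{5.1}
$$

### 5.1. Orthogonal coordinates on the half-space

Let $0<\phi<\pi/2$ and $\omega=(\omega_1,\bar\omega)\in S^d$. Abbreviate
$$
c=\cos\phi,\qquad s=\sin\phi,\qquad y=1-c\,\omega_1,
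$$
and define
$$
\rho=\frac{c^\kappa}s,\qquad z=\rho c+\kappa\int_0^\phi\cos^\kappa t\,dt,\qquad N=\frac{(\omega_1-c,\ s\,\bar\omega)}y,\qquad Y(\phi,\omega)=z\,e_1+\rho N .
$$

**Lemma 7.** *The map $Y$ is a diffeomorphism of $(0,\pi/2)\times S^d$ onto $H\setminus\{\ell e_1\}$. The curves $\phi\mapsto Y(\phi,\omega)$ are orthogonal to the spheres $\{\phi=\mathrm{const}\}$ and have speed $V$. These spheres have area element $J\,d\omega$. Here*
$$
V=c^{\kappa-1}\Big(\kappa-1+\frac1y\Big),\qquad J=\Big(\frac{c^\kappa}y\Big)^d .
$$
*For $\omega\ne e_1$, the curve $Y(\cdot,\omega)$ joins a point of $\partial H$ to $\ell e_1$.*

*Proof.* One checks that $|N|=1$. In the stereographic coordinate $\bar\omega/(1-\omega_1)$, the map $\omega\mapsto N$ is the dilation by $s/(1+c)$. So it is a conformal diffeomorphism of $S^d$, and its conformal factor is $s/y$. Hence $J=(\rho s/y)^d$, as claimed.

Writing a dot for $\partial_\phi$, direct calculation gives
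$$
\dot\rho=-c^{\kappa-1}\Big(\kappa-1+\frac1{s^2}\Big),\qquad \dot z=-\frac\rho s,\qquad \dot N=\frac{e_1-N_1N}s,\qquad 1+cN_1=\frac{s^2}y .
$$
Therefore
$$
\dot Y=\Big(\dot\rho-\frac{\rho N_1}s\Big)N=-c^{\kappa-1}\Big(\kappa-1+\frac{1+cN_1}{s^2}\Big)N=-VN .
$$
This proves the orthogonality and the formula for the speed. The Jacobian of $Y$ has absolute value $VJ>0$.

Since $|\dot z|<-\dot\rho$, the balls $B_\rho(ze_1)$ are strictly nested. As $\phi\to\pi/2$ they shrink to $\ell e_1$. As $\phi\to0$ we have $\rho\to\infty$ and $z-\rho\to0$, so they exhaust $H$. Thus $Y$ is bijective, and hence a diffeomorphism. Finally,
$$
Y=\Big(\kappa\int_0^\phi\cos^\kappa t\,dt\Big)e_1+\frac{c^\kappa}y\,(s\,\omega_1,\ \bar\omega).
$$
For $\omega\ne e_1$ this tends to $(0,\bar\omega/(1-\omega_1))\in\partial H$ as $\phi\to0$. ∎

Both of our bounds depend only on the quantity
$$
VJ^{-1/m}=\kappa\,c^{\kappa-2}\,g(y),\qquad g(y)=y^{1/\kappa}\Big(1+\frac{1/y-1}\kappa\Big). \tag{5.2}
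$$
We have
$$
g(1)=1,\qquad g'(y)=\varepsilon(1-\varepsilon)\,y^{-1-\varepsilon}(y-1). \tag{5.3}
$$
Since $y=1-c\,\omega_1$ lies between $1$ and $1-\omega_1$, it follows that
$$
1\le g(y)\le g(1-\omega_1). \tag{5.4}
$$

Let $\mathbb E_\omega$ denote the average over $S^d$. Let $\mathbb E_\phi$ denote the average over $(0,\pi/2)$ with weight proportional to $c^{\kappa-2}$. From $\int_0^{\pi/2}c^\kappa\,d\phi=\varepsilon\int_0^{\pi/2}c^{\kappa-2}\,d\phi$ we get
$$
\kappa\int_0^{\pi/2}c^{\kappa-2}\,d\phi=\frac\ell\varepsilon,\qquad \mathbb E_\phi\,c^2=\varepsilon. \tag{5.5}
$$

### 5.2. The two bounds

**Proposition 8.** *Write $g=g(1-\omega_1\cos\phi)$ and $F(\phi)=\big(\mathbb E_\omega[g^{-m}]\big)^{-1}$. Then*
$$
\Big(\mathbb E_\phi\big[F^{1/m}\big]\Big)^m\ \le\ \frac{C_{n,p}^{\,p}}{A_{n,p}}\ \le\ \Big(\mathbb E_\omega\big[(\mathbb E_\phi\,g)^{-m}\big]\Big)^{-1}\ \le\ F(0). \tag{5.6}
$$

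*Proof.* By (5.4), $1\le F(\phi)\le F(0)<\infty$, and the last inequality in (5.6) holds.

Let $w$ be smooth and admissible for $K$. For $\omega\ne e_1$, integrate along $Y(\cdot,\omega)$ and apply Hölder's inequality:
$$
1\le\int_0^{\pi/2}|\nabla w|\,V\,d\phi\le\Big(\int_0^{\pi/2}|\nabla w|^p\,VJ\,d\phi\Big)^{1/p}\Big(\int_0^{\pi/2}VJ^{-1/m}\,d\phi\Big)^{m/p}.
$$
Since $dx=VJ\,d\phi\,d\omega$, integration in $\omega$ together with (5.2) and (5.5) gives
$$
K\ge|S^d|\,(\varepsilon/\ell)^m\;\mathbb E_\omega\big[(\mathbb E_\phi\,g)^{-m}\big].
$$
By (5.1), this is the middle inequality in (5.6).

For the first inequality, put
$$
k(\phi)=\kappa\,c^{\kappa-2}F(\phi)^{1/m},\qquad I=\int_0^{\pi/2}k\,d\phi=\frac\ell\varepsilon\,\mathbb E_\phi\big[F^{1/m}\big]<\infty,
$$
and define $w(Y(\phi,\omega))=I^{-1}\int_0^\phi k$. This function is smooth in $H\setminus\{\ell e_1\}$. It extends continuously by $0$ on $\partial H$ and by $1$ at $\ell e_1$. By orthogonality, $|\nabla w|=k/(IV)$. By (5.2), $\int_{S^d}V^{-m}J\,d\omega=|S^d|\,k^{-m}$. Hence
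$$
\int_H|\nabla w|^p\,dx=I^{-p}\int_0^{\pi/2}k^p\int_{S^d}V^{-m}J\,d\omega\,d\phi=|S^d|\,I^{-m}.
$$
The odd extension of $w$ is admissible, so $K\le|S^d|\,I^{-m}$. By (5.1), this is the first inequality. ∎

### 5.3. Evaluation of the bounds

**Proof of (1.7).** By (5.3), $g>1$ when $\omega_1\ne0$. So $F>1$ on $(0,\pi/2)$, and (5.6) gives $C_{n,p}^p>A_{n,p}$.

To compute $F(0)$, put $y=1-\omega_1$ and $\eta=\bar\omega/y\in\mathbb R^d$. Then $d\eta=y^{-d}\,d\omega$ and $1/y-1=(|\eta|^2-1)/2$. Using $m=\kappa d$ and $1+t<e^t$ for $t\ne0$, we find
$$
\frac{|S^d|}{F(0)}=\int_{\mathbb R^d}\Big(1+\frac{|\eta|^2-1}{2\kappa}\Big)^{-m}d\eta
>\int_{\mathbb R^d}e^{-d(|\eta|^2-1)/2}\,d\eta=\Big(\frac{2\pi e}d\Big)^{d/2}. \tag{5.7}
$$
Thus $F(0)<\gamma_n$, and (1.7) follows.

With $x=d/2$ we have $\gamma_n=2\sqrt\pi\,(x/e)^x/\Gamma(x+\frac12)$. This decreases in $x$ by the classical inequality $\psi(x+\frac12)>\log x$, where $\psi=\Gamma'/\Gamma$. It tends to $\sqrt2$ by Stirling's formula.

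**The limit $p\downarrow n$.** Suppose $\varepsilon\le\frac14$. By (5.3),
$$
g-1\le\varepsilon\int_0^{c|\omega_1|}t\,(1-t)^{-5/4}\,dt\le\varepsilon c^2\int_0^{|\omega_1|}(1-t)^{-5/4}\,dt\le4\varepsilon c^2\,(1-|\omega_1|)^{-1/4}.
$$
The last factor is integrable on $S^d$ for every $d\ge1$. By (5.5), $\mathbb E_\omega\mathbb E_\phi\,g=1+O(\varepsilon^2)$. Jensen's inequality in (5.6) gives
$$
1<C_{n,p}^{\,p}/A_{n,p}\le(\mathbb E_\omega\mathbb E_\phi\,g)^m=1+O\big((p-n)^2\big).
$$
The stated asymptotic formula follows because $\ell\to1$ and $\varepsilon^{p-n}\to1$.

**The limit $p\to\infty$.** Fix $n$. As $(p,\phi)\to(\infty,0)$, for each $\omega\neq e_1$,
$$
g^{-m}\to(1-\omega_1)^{-d}\exp\Big(-\frac{d\,\omega_1}{1-\omega_1}\Big).
$$
Since $g^{-m}\le1$, dominated convergence and the Gaussian integral in (5.7) give $F(\phi)\to\gamma_n$ in this joint limit.

By (5.5), $\mathbb E_\phi\sin^2\phi=1/\kappa\to0$, so the weight concentrates at $\phi=0$. Since $0\le\log F\le\log\gamma_n$, we obtain $\mathbb E_\phi\log F\to\log\gamma_n$. By (5.6) and Jensen's inequality,
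$$
\exp(\mathbb E_\phi\log F)\le C_{n,p}^{\,p}/A_{n,p}<\gamma_n .
$$
So the ratio tends to $\gamma_n$. Finally, $2\ell\sim\sqrt{2\pi m/d}$ and $\varepsilon^{-m}\to e^d$. Hence $\gamma_nA_{n,p}\sim(em)^{d/2}\sim(ep)^{d/2}$. This proves part 1.

**The bound for $n\ge3$.** The first integral in (5.7) is a Beta integral, and it gives
$$
F(0)=|S^d|\Big(\frac d{2\pi}\Big)^{d/2}\,\frac{\Gamma(m)\,(m-\frac d2)^{m-d/2}}{m^m\,\Gamma(m-\frac d2)} .
$$
This equals $1$ at $m=d$, where $g\equiv1$. The classical bound $\psi'(x)<\frac1x+\frac1{2x^2}+\frac1{6x^3}$ gives $\psi'(x)-\frac1x\le\frac2{3x^2}$ for $x\ge1$. So for $m\ge d\ge2$,
$$
\partial_m\log F(0)=\int_{m-d/2}^m\Big(\psi'(x)-\frac1x\Big)dx\le\frac23\Big(\frac1{m-d/2}-\frac1m\Big).
$$
Integrating from $m=d$ gives $\log F(0)\le\frac23\log(1+\varepsilon)\le\frac23\varepsilon$. Hence, for $p>n\ge3$,
$$
\log\frac{C_{n,p}}{A_{n,p}^{1/p}}\le\frac23\cdot\frac{p-3}{p(p-1)}\le\frac23\,(5-2\sqrt6)<\log1.07 .
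$$
This proves part 2 and completes the proof of Theorem 3. ∎
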